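\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfusetitle]{hyperref}
\hypersetup{colorlinks,linkcolor=blue,citecolor=cyan}

\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{eg}{Example}
\newtheorem{qn}{Question}

\newcommand{\car}{\curvearrowright}
\newcommand{\mb}{\mathbb}
\newcommand{\N}{\mb N}
\newcommand{\Q}{\mb Q}
\newcommand{\R}{\mb R}
\newcommand{\Z}{\mb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Bernoulli shifts have no tame invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
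  We show that a Bernoulli shift of a non-amenable group has no nontrivial Borel homomorphism
  to the orbit equivalence relation of a tame action.
  Tame actions include all isometric, projective and circle actions,
  as well as the actions classifying torsion-free abelian groups of finite rank,
  so none of these lies above the universal treeable equivalence relation.
  In particular,
  the coset equivalence relations of countable subgroups of Polish groups
  are not cofinal among free actions,
  which answers a question of Frisch and Shinko.
  We also show that a countable group of diffeomorphisms of a manifold
  never generates a universal countable Borel equivalence relation.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about how the dynamics of an action of a countable group
limits the Borel complexity of its orbit equivalence relation.
The motivating example is the translation action of a countable subgroup $\Gamma$ of a Polish group $G$,
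whose orbit equivalence relation is denoted by $G/\Gamma$.
Frisch and Shinko \cite{FS19} proved that $G/\Gamma$ is hyperfinite whenever $\Gamma$ is normal.
They asked how complicated it can be in general,
and specifically whether these relations are cofinal among the orbit equivalence relations of free actions.

Countable Borel equivalence relations are compared by Borel reducibility,
and there are three standard benchmarks.
The hyperfinite relations are at the bottom,
and the universal relation $E_\infty$ is at the top \cite{DJK94}.
In between, and far below $E_\infty$,
is the universal treeable relation $E_{\infty T}$,
given by the free part of the shift $F_2\car 2^{F_2}$ \cite{JKL02}.
The usual way to show that a relation is not universal is through cocycle superrigidity.
This is how Thomas treated isomorphism of torsion-free abelian groups of finite rank \cite{Tho03},
and all free actions \cite{Tho09}.
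Such arguments need control over stabilizers,
and they cannot exclude a reduction from $E_{\infty T}$,
since free groups have no cocycle superrigidity.

A different obstruction was found by Hjorth \cite{Hjo05},
who showed that $E_{\infty T}$ does not reduce to any modular action,
that is, to any inverse limit of actions on countable sets.
Kechris \cite{Kec07} and Epstein--Tsankov \cite{ET10} explained this in terms of unitary representations,
and their results cover Bernoulli shifts of all non-amenable groups.
We show that modularity can be replaced by the Borel version
of a much weaker condition from topological dynamics.

\begin{defn}
  Let $\Gamma\car Y$ be a Borel action of a countable group.
  A bounded Borel function $\phi:Y\to\R$ is \textbf{tame}
  if every sequence of translates $y\mapsto\phi(\gamma_n y)$ has a pointwise convergent subsequence.
  The action is \textbf{tame} if there are countably many tame functions which separate the points of $Y$.
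\end{defn}

A continuous action on a compact metrizable space is tame
in the sense of K\"ohler and Glasner \cite{Koh95, Gla06}
exactly when all continuous functions are tame,
and the only alternative is that its enveloping semigroup contains a copy of $\beta\N$ \cite{GM06}.
We give many examples of tame actions in Section~\ref{Preliminaries}.
Our main result is that their orbits cannot serve even as partial invariants for a Bernoulli shift:

\begin{thm}\label{ThmTame}
  Let $\Lambda$ be a countable non-amenable group,
  and let $\Gamma\car Y$ be a tame Borel action of a countable group.
  Then every Borel homomorphism from a Bernoulli shift of $\Lambda$ to $E^Y_\Gamma$
  maps a conull set into a single orbit.
\end{thm}

There is no hypothesis on $\Gamma$ or on its stabilizers,
and $\Lambda$ may be free.
The same conclusion follows for distal actions (Corollary~\ref{CorDistal}).
Actions by diffeomorphisms are often not tame,
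but they are subject to a second obstruction,
which comes from finite dimensionality:

\begin{thm}\label{ThmLip}
  Let $\Lambda$ be a countable non-amenable group,
  and let $F$ be a countable Borel equivalence relation on a Borel subset of $\R^d$
  which is covered by the graphs of countably many Lipschitz maps $\R^d\to\R^d$.
  Then no Borel homomorphism from the Bernoulli shift $[0,1]^\Lambda$ to $F$
  is countable-to-one on a conull set.
\end{thm}

Together, these apply to many of the actions that occur in practice:

\begin{cor}\label{CorList}
  The relation $E_{\infty T}$ is not Borel reducible to any of the following,
  and in particular none of them is universal:
  \begin{enumerate}
    \item $G/\Gamma$, for a countable subgroup $\Gamma$ of a Polish group $G$;
    \item isomorphism of torsion-free abelian groups of rank $n$, for $n$ finite;
    \item the orbit equivalence relation of a countable group
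      of isometries of a Polish metric space,
      of projective transformations over a local field,
      or of homeomorphisms of the line or the circle;
    \item the orbit equivalence relation of a tame or distal continuous action
      of a countable group on a compact metrizable space;
    \item the orbit equivalence relation of a countable group
      of $C^1$ diffeomorphisms of a second countable manifold.
  \end{enumerate}
\end{cor}

The first item answers the cofinality question of Frisch and Shinko:
the relations $G/\Gamma$ do not even dominate the free actions of $F_2$.
(Failure of cofinality by itself can also be deduced from Popa's superrigidity theorem \cite{Pop07},
using a Bernoulli shift of a group with property (T).)
This is not because they have a common bound,
as we show by adapting an argument of Thomas \cite{Tho09}:

\begin{thm}\label{ThmUnbdd}
  Let $F$ be the orbit equivalence relation of a free Borel action of a countable group.
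  Then there are a profinite Polish group $G$ and a countable subgroup $\Gamma\le G$
  such that $G/\Gamma$ is not Borel reducible to $F$.
\end{thm}

We do not obtain a complete list of the possible complexities of $G/\Gamma$.
Our methods are measure-theoretic,
so they also say nothing about the hyperfiniteness of actions of amenable groups.

To prove Theorem~\ref{ThmTame},
we perturb a random point by smaller and smaller amounts of noise,
and show that the images of the perturbed points witness a failure of tameness.
Playing a deformation of a Bernoulli shift against spectral gap is an idea of Popa \cite{Pop07, Pop08}.
The recursion in Proposition~\ref{Core} is of the kind used by Steifer \cite{Ste26}
in his proof that Turing equivalence is not universal,
and the counting in the proof of Theorem~\ref{ThmLip} is in the spirit of \cite{Hjo05}.

\section{Preliminaries and examples}\label{Preliminaries}
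\subsection{Descriptive set theory}
Our general reference is \cite{Kec95}.
We write $E^Y_\Gamma$ for the orbit equivalence relation of a Borel action $\Gamma\car Y$
of a countable group on a standard Borel space.
Let $E$ and $F$ be countable Borel equivalence relations on $X$ and $Y$.
A Borel map $f:X\to Y$ is a \textbf{homomorphism} from $E$ to $F$ if $xEx'$ implies $f(x)Ff(x')$,
and it is a \textbf{reduction} if the converse holds as well.
Reductions are countable-to-one.
Every free Borel action of $F_2$ reduces to $E_{\infty T}$ (see \cite{JKL02}).

If $X$ carries a probability measure,
we call a homomorphism \textbf{trivial} if it maps a conull set into one $F$-class.
A homomorphism defined on an invariant conull Borel set extends to all of $X$ by a constant,
so we will not distinguish between the two.

\subsection{Bernoulli shifts}\label{Bernoulli}
A \textbf{Bernoulli shift} of a countable group $\Lambda$
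is the shift action on $(\Omega_0^\Lambda, m_0^\Lambda)$,
where $(\Omega_0,m_0)$ is a standard probability space.
A finite product of Bernoulli shifts, with the diagonal action, is again a Bernoulli shift.

For the rest of the paper,
we fix a countable non-amenable group $\Lambda$.
Given a finitely supported symmetric probability measure $p$ on $\Lambda$
and a function $g$ on a $\Lambda$-set,
let
\[
  Pg(\omega) := \sum_{s\in\Lambda} p(s)g(s\omega).
\]
By Kesten's theorem \cite{Kes59},
there is such a $p$ for which $P$ has norm less than $1$ on $\ell^2(\Lambda)$.
Passing to a convolution power,
we fix $p$ so that this norm is at most $1/40$,
and we let $S$ be its support.
For any Bernoulli shift $(\Omega,m)$,
the space of mean zero functions in $L^2(\Omega,m)$
has an orthonormal basis which $\Lambda$ permutes with finite stabilizers,
so it embeds in a multiple of $\ell^2(\Lambda)$ (see \cite{KT08}).
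Thus for every Borel set $A\subset\Omega$,
\begin{equation}\label{Gap}
  \|P1_A - m(A)\|_2 \le \tfrac1{40}\sqrt{m(A)}.
\end{equation}

Let $X := (\Z/2\Z)^{\Lambda\times\N}$,
a compact abelian group with Haar measure $\mu$,
on which $\Lambda$ acts by automorphisms.
This is a copy of the Bernoulli shift $[0,1]^\Lambda$,
and it factors onto every Bernoulli shift of $\Lambda$.
For $0 < t\le 1/2$,
let $\beta_t$ be the product measure on $X$ under which each coordinate is $1$ with probability $t$.
Then $(X,\beta_t)$ is also a Bernoulli shift.
Translation by a finitely supported $\tau\in X$ preserves the $\beta_t$-null sets,
and by the Kolmogorov zero-one law,
a Borel function invariant under all of these translations is constant $\beta_t$-almost everywhere.

We need two facts about noise.
The first is Bonami's hypercontractive inequality \cite{Bon70}:
if $T_tg(x) := \int g(x+\xi)\,d\beta_t(\xi)$ and $q := 1+(1-2t)^2 < 2$, then
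\begin{equation}\label{Bonami}
  \|T_tg\|_{L^2(\mu)}\le\|g\|_{L^q(\mu)}.
\end{equation}
The second is that small noise rarely changes the value of a given function.

\begin{lem}\label{Noise}
  Let $h$ be a Borel function from $X$ to a countable set, and let $\ve > 0$.
  Then there is $r > 0$ such that $\Pr[h(x)\ne h(x+\xi)]\le\ve$
  whenever $x$ has law $\mu$,
  and $\xi$ is a random element of $X$, independent of $x$,
  each of whose coordinates is $1$ with probability at most $r$.
\end{lem}

\begin{proof}
  Choose a function $h'$ depending only on a nonempty finite set $J$ of coordinates,
  with $\mu(h\ne h')\le\ve/3$.
  Since $x+\xi$ has law $\mu$,
  we can take $r = \ve/(3|J|)$.
\end{proof}

\subsection{Tame actions}
Tameness passes to invariant Borel subsets.
It also passes to countable products with the diagonal action,
since tame functions pull back along equivariant maps.

Sets $A_1,\ldots,A_k$ are \textbf{independent}
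if each of the $2^k$ patterns of membership is realized by some point.
If $A\subset Y$ is Borel and there is a $k$ such that no $k$ translates of $A$ are independent,
then $1_A$ is tame.
Indeed, by Ramsey's theorem,
any sequence of translates has a subsequence in which every increasing $k$-tuple omits the same pattern,
whereas a point at which this subsequence diverges realizes that pattern on some increasing $k$-tuple.

\begin{eg}\label{Examples}
  The following actions of countable groups are tame.
  \begin{enumerate}
    \item Any isometric action on a separable metric space $(Y,d)$ with standard Borel structure.
      The functions $\min(1,d(\cdot,z))$, for $z$ in a countable dense set, separate points.
      Their translates are $1$-Lipschitz,
      so a subsequence converging on a countable dense set converges everywhere.
      This includes the translation action $\Gamma\car G$ on a Polish group,
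      since $G$ has a compatible left-invariant metric.
      It also includes all actions on countable sets,
      and hence modular actions are tame.
    \item Any action by homeomorphisms on the line or the circle.
      Countably many arcs separate points,
      and five arcs are never independent,
      since they realize at most $21$ patterns.
    \item Any linear action on the projective space $\mathbf P(V)$
      of a finite-dimensional vector space $V$ over a local field.
      After rescaling,
      a sequence of injective linear maps has a subsequence converging to a nonzero linear map $T$,
      and the projective maps then converge off $\mathbf P(\ker T)$.
      Restricting to $\ker T$ and repeating,
      we obtain a subsequence which converges everywhere,
      so every continuous function is tame.
      This includes affine actions and actions on Grassmannians.
    \item The action of $\GL_n(\Q)$ on the space of rank $n$ subgroups of $\Q^n$,
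      whose orbit equivalence relation is isomorphism of torsion-free abelian groups of rank $n$.
      For $v\in\Q^n$ and a prime $\ell$,
      let $A_{v,\ell} := \{H : v\in\Z_{(\ell)}H\}$,
      where $\Z_{(\ell)}$ is the localization at $\ell$.
      These sets separate points, since $H = \bigcap_\ell\Z_{(\ell)}H$,
      and $\gamma A_{v,\ell} = A_{\gamma v,\ell}$.
      Among any $n+1$ vectors,
      one is a $\Z_{(\ell)}$-linear combination of the others
      (divide a linear relation by a coefficient of least $\ell$-adic valuation).
      So no $n+1$ translates of $A_{v,\ell}$ are independent.
  \end{enumerate}
\end{eg}

By the third example,
the action $\SL_2(\Z)\car\R^2/\Z^2$ reduces to a tame action,
although its Koopman representation on mean zero functions is weakly contained in the regular representation.
So in contrast to the modular case,
Theorem~\ref{ThmTame} is not a consequence of spectral gap alone.

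\section{Proofs}
We begin by showing that a large subset of a Bernoulli shift
contains a large set which is nearly closed under $S$ at each of its points.

\begin{prop}\label{Core}
  Let $(\Omega,m)$ be a Bernoulli shift of $\Lambda$,
  let $\ve\le 1/40$,
  and let $C\subset\Omega$ be a Borel set with $m(C)\ge 1-\ve$.
  Then there is a Borel set $K\subset C$ with $m(K)\ge 1-2\ve$
  such that $P1_K\ge 9/10$ at every point of $K$.
\end{prop}

\begin{proof}
  Define an increasing sequence of sets by $D_0 := \Omega\setminus C$ and
  \[
    D_{j+1} := D_0\cup\{P1_{D_j} > 1/10\}.
  \]
  Suppose that $m(D_j)\le 2\ve$, so that $m(D_j)\le 1/20$.
  By Chebyshev's inequality and \eqref{Gap},
  \[
    m(P1_{D_j} > 1/10)
    \le 400\,\|P1_{D_j} - m(D_j)\|_2^2
    \le m(D_j)/4,
  \]
  and thus $m(D_{j+1})\le 2\ve$.
  So $D := \bigcup_j D_j$ has measure at most $2\ve$.
  Outside $D$ we have $P1_D = \lim_j P1_{D_j}\le 1/10$,
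  so we can take $K := \Omega\setminus D$.
\end{proof}

We turn to the main theorem.

\begin{proof}[Proof of Theorem~\ref{ThmTame}]
  Since $X$ factors onto every Bernoulli shift,
  it suffices to consider a Borel homomorphism $f$ from $E^X_\Lambda$ to $E^Y_\Gamma$.
  Suppose that $f$ is not trivial.
  By ergodicity, $f_*\mu$ has no atoms.
  Let $\Phi$ be any countable family of bounded Borel functions separating the points of $Y$.
  We will find a member of $\Phi$ which is not tame.

  Fix a Borel map $\alpha:S\times X\to\Gamma$ such that
  \[
    f(sx) = \alpha(s,x)f(x).
  \]
  For $k\ge 1$ and a family $\mathcal A$ of nonempty finite subsets of $X$,
  let $\Theta_k(\mathcal A)$ be the family of nonempty finite sets $a\subset X$ such that
  \[
    p\bigl(\{s\in S : \text{$\alpha(s,\cdot)$ is constant on $a$, and $sa\in\mathcal A$}\}\bigr)
    \ge 1 - k/10.
  \]
  Starting from the family of all nonempty finite sets and iterating $\Theta_k$,
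  we get a decreasing sequence of Borel families.
  Let $\K_k$ be its intersection.
  Since $S$ is finite, we have $\Theta_k(\K_k) = \K_k$.
  Since $\Theta_k$ is monotone,
  $\K_k$ contains every family $\mathcal A$ with $\mathcal A\subset\Theta_k(\mathcal A)$.
  It follows that $\K_k\subset\K_{k+1}$, and that
  \begin{enumerate}
    \item[(a)] every nonempty subset of a member of $\K_k$ is in $\K_k$;
    \item[(b)] if $a\in\K_k$, $b\in\K_l$ and $a\cap b\ne\emptyset$, then $a\cup b\in\K_{k+l}$.
  \end{enumerate}
  (Take $\mathcal A$ to be the family of all such subsets, or of all such unions.)

  Let $(\Omega,m)$ be a Bernoulli shift,
  let $z_1,\ldots,z_N:\Omega\to X$ be equivariant Borel maps,
  and let $z(\omega) := \{z_1(\omega),\ldots,z_N(\omega)\}$.
  The next two lemmas concern this situation.

  \begin{lem}\label{Large}
    Let $\ve\le 1/40$,
    and let $C\subset\Omega$ be a Borel set with $m(C)\ge 1-\ve$,
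    such that $\alpha(s,\cdot)$ is constant on $z(\omega)$ for all $s\in S$ and $\omega\in C$.
    Then
    \[
      m(\{\omega\in C : z(\omega)\in\K_1\})\ge 1-2\ve.
    \]
  \end{lem}

  \begin{proof}
    Let $K\subset C$ be as in Proposition~\ref{Core}.
    The family $\mathcal A := \{z(\omega):\omega\in K\}$ satisfies $\mathcal A\subset\Theta_1(\mathcal A)$.
  \end{proof}

  \begin{lem}\label{Ergodic}
    Let $A := \{\omega : z(\omega)\in\K_4\}$,
    and let $Z\subset Y^N$ be a Borel set invariant under the diagonal action of $\Gamma$.
    If $(f(z_i(\omega)))_{i\le N}\in Z$ for a non-null set of $\omega\in A$,
    then this holds for almost every $\omega\in A$.
  \end{lem}

  \begin{proof}
    Split $A$ into two parts according to whether the tuple lies in $Z$,
    and let $A'$ be either part.
    If $\alpha(s,\cdot)$ is constant on $z(\omega)$,
    then the tuples at $\omega$ and $s\omega$ are in the same $\Gamma$-orbit.
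    Thus $P1_{A'}\ge 3/5$ on $A'$,
    and by \eqref{Gap},
    \[
      \tfrac35 m(A')
      \le \langle P1_{A'},1_{A'}\rangle
      \le m(A')^2 + \tfrac1{40}m(A').
    \]
    So $A'$ is either null or of measure greater than $1/2$,
    and the latter cannot hold for both parts.
  \end{proof}

  Next, we find a finite perturbation which changes $f$ while remaining compatible with $\alpha$.

  \begin{lem}\label{Flip}
    There are a function $\phi\in\Phi$, rationals $\theta < \theta'$, and a finitely supported $\tau\in X$
    such that, writing $U := \{\phi < \theta\}$ and $V := \{\phi > \theta'\}$,
    the set
    \[
      B := \{x\in X : \{x,x+\tau\}\in\K_2,\ f(x)\in U,\ f(x+\tau)\in V\}
    \]
    has positive measure.
  \end{lem}

  \begin{proof}
    Suppose not.
    Since $\Phi$ separates points and $\mu$ is translation invariant,
    almost every $y\in X$ has the following property:
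    for every finitely supported $\tau$,
    \begin{equation}\label{NoFlip}
      \{y,y+\tau\}\in\K_2 \implies f(y) = f(y+\tau).
    \end{equation}
    For $x\in X$, let $A_x := \{\xi : \{x,x+\xi\}\in\K_1\}$.
    Apply Lemma~\ref{Noise} to the function $x\mapsto(\alpha(s,x))_{s\in S}$ with $\ve = 1/40$,
    and then apply Lemma~\ref{Large} to $(X^2,\mu\times\beta_t)$.
    We get some $t > 0$ with $\int\beta_t(A_x)\,d\mu(x) > 0$.

    If $\xi$ and $\xi+\tau$ are both in $A_x$,
    then $\{x+\xi,x+\xi+\tau\}\in\K_2$ by (a) and (b).
    So by \eqref{NoFlip} and Fubini,
    for almost every $x$ we can remove a $\beta_t$-null set from $A_x$
    so that $\xi\mapsto f(x+\xi)$ agrees at any two remaining points
    which differ in finitely many coordinates.
    By the zero-one law,
    this function is constant almost everywhere on $A_x$.
    Thus if $x,\xi,\xi'$ are independent with laws $\mu,\beta_t,\beta_t$, then
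    \[
      \Pr[f(x+\xi) = f(x+\xi')] \ge \int\beta_t(A_x)^2\,d\mu(x) > 0.
    \]
    On the other hand, let $\eta > 0$.
    Since $f_*\mu$ has no atoms,
    $Y$ has a finite Borel partition whose preimages $C_i\subset X$ have measure at most $\eta$.
    By \eqref{Bonami}, the same probability is at most
    \[
      \sum_i\|T_t1_{C_i}\|_2^2
      \le \sum_i\mu(C_i)^{2/q}
      \le \eta^{2/q-1}.
    \]
    Letting $\eta\to 0$ gives a contradiction.
  \end{proof}

  Fix $\phi$, $\tau$, $U$, $V$ and $B$ as in Lemma~\ref{Flip}.
  We will show that $\phi$ is not tame.
  Let $\ve := \min(1/40,\mu(B)/5)$,
  and let $h(x)$ record the tuple $(\alpha(s,x))_{s\in S}$,
  together with whether $f(x)\in U$ and whether $f(x)\in V$.

  Let $x,\xi_0,\xi_1,\ldots$ be independent with laws $\mu,\beta_{t_0},\beta_{t_1},\ldots$,
  where the $t_n$ will be chosen in a moment.
  We identify $n$ with $\{0,\ldots,n-1\}$, and write
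  \[
    x_u := x+\sum_{i\in u}\xi_i,
    \qquad
    c_n := \{x_u : u\subset n\}.
  \]
  Say that $\gamma\in\Gamma$ \textbf{detects} $n$ if for all $u\subset n$,
  \[
    \gamma f(x_u)\in U
    \qquad\text{and}\qquad
    \gamma f(x_u+\xi_n)\in V.
  \]
  Let $\gamma_n$ be the first element detecting $n$ in a fixed enumeration of $\Gamma$,
  or the identity if there is none.
  This is a Borel function of $(x,\xi_0,\ldots,\xi_n)$.

  We choose $t_n$ and an auxiliary $r_n > 0$ by recursion.
  Using Lemma~\ref{Noise},
  take $t_n\in(0,1/2]$ such that
  \begin{equation}\label{Rates}
    \Pr[h(x)\ne h(x+\xi_n)]\le\frac{\ve}{2\cdot 4^n},
    \qquad
    t_n\le 2^{j-n}r_j\quad\text{for all $j < n$}.
  \end{equation}
  The law of $\gamma_n$ is now determined,
  so there is a finite set $\Gamma_n\subset\Gamma$ with $\Pr[\gamma_n\notin\Gamma_n]\le 2^{-n}$.
  Let $h_n(x)$ record, for each $\gamma\in\Gamma_n$,
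  whether $\gamma f(x)\in U$ and whether $\gamma f(x)\in V$.
  Let $r_n$ be given by Lemma~\ref{Noise} for $h_n$ and $2^{-n}$.
  This completes the recursion.
  We have $\sum_{i>n}t_i\le r_n$.
  In particular,
  almost surely each coordinate is nonzero in only finitely many $\xi_i$,
  so $x_u$ is defined for every $u\subset\N$.

  Let $R_n$ be the event that $h$ is constant on $c_n$ and $c_n\in\K_1$.
  Since $c_{i+1} = c_i\cup(c_i+\xi_i)$,
  it follows from \eqref{Rates} that $h$ is nonconstant on $c_n$ with probability at most
  $\sum_{i<n}2^i\ve/(2\cdot 4^i)\le\ve$.
  So $\Pr[R_n]\ge 1-2\ve$ by Lemma~\ref{Large}.
  These events decrease by (a),
  and thus $R := \bigcap_n R_n$ has positive probability.

  \begin{lem}\label{Detect}
    Almost surely on $R$, the element $\gamma_n$ detects $n$ for every $n$.
  \end{lem}

  \begin{proof}
    Fix $n$.
    The tuple $(x,\xi_0,\ldots,\xi_n)$ ranges over a Bernoulli shift,
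    and the existence of an element detecting $n$
    is a $\Gamma$-invariant Borel condition on $(f(x_u))_{u\subset n+1}$.
    On $R$ we have $c_{n+1}\in\K_4$.
    So by Lemma~\ref{Ergodic},
    it suffices to show that with positive probability,
    $c_{n+1}\in\K_4$ and the identity detects $n$.

    Let $Q$ be the event that $x\in B$,
    that $R_n$ holds,
    and that $R_{n+1}$ holds after $x$ is replaced by $x+\tau$.
    This replacement preserves the joint law,
    so $\Pr[Q]\ge\mu(B)-4\ve > 0$.
    On $Q$, we have
    \[
      x\in c_n\in\K_1,
      \qquad
      \{x,x+\tau\}\in\K_2,
      \qquad
      x+\tau\in c_{n+1}+\tau\in\K_1,
    \]
    so $c_n\cup(c_n+\xi_n+\tau)\in\K_4$ by (a) and (b).
    Since $h$ is constant on $c_n$ and on $c_{n+1}+\tau$,
    we also have $f(c_n)\subset U$ and $f(c_n+\xi_n+\tau)\subset V$.
    Therefore the image of $Q$ under $\xi_n\mapsto\xi_n+\tau$ is contained in the desired event.
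    This image is non-null, since $\tau$ is finitely supported.
  \end{proof}

  Now fix $u\subset\N$.
  The point $x_{u\cap(n+1)}$ has law $\mu$,
  and $x_u$ is obtained from it by adding independent noise
  each of whose coordinates is $1$ with probability at most $r_n$.
  So outside an event of probability $2^{1-n}$,
  we have $\gamma_n\in\Gamma_n$ and $h_n(x_u) = h_n(x_{u\cap(n+1)})$.
  By Lemma~\ref{Detect} and Borel--Cantelli,
  almost surely on $R$,
  all but finitely many $n$ satisfy
  \begin{equation}\label{Pattern}
    \gamma_n f(x_u)\in V \ \text{ if $n\in u$},
    \qquad
    \gamma_n f(x_u)\in U \ \text{ if $n\notin u$}.
  \end{equation}
  By Fubini,
  we can fix values of $x,\xi_0,\xi_1,\ldots$, and hence of the $\gamma_n$,
  so that for almost every $u\subset\N$ with respect to the coin-tossing measure,
  \eqref{Pattern} holds for all but finitely many $n$.
  Given an infinite set $I\subset\N$,
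  almost every $u$ makes both $I\cap u$ and $I\setminus u$ infinite,
  and then the sequence $(\phi(\gamma_n f(x_u)))_{n\in I}$ diverges.
  Thus no subsequence of the translates of $\phi$ by the $\gamma_n$ converges pointwise,
  and $\phi$ is not tame.
\end{proof}

Since Theorem~\ref{ThmTame} applies to all countable groups $\Gamma$,
it can be applied to stabilizers, and so iterated along extensions.

\begin{cor}\label{CorDistal}
  Let $\Gamma\car Y$ be a distal continuous action of a countable group on a compact metrizable space.
  Then every Borel homomorphism from a Bernoulli shift of $\Lambda$ to $E^Y_\Gamma$ is trivial.
\end{cor}

\begin{proof}
  Let $f$ be a homomorphism.
  By ergodicity, the orbit closure of $f(x)$ is constant almost everywhere.
  Orbit closures of distal actions are minimal,
  so we can assume that $Y$ is minimal.
  By Furstenberg's structure theorem \cite{Fur63},
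  $Y$ is then the top of a tower of factors $\pi_\eta:Y\to Y_\eta$ of countable height,
  where $Y_0$ is a point,
  each $Y_{\eta+1}\to Y_\eta$ is an isometric extension,
  and limit stages are inverse limits.
  We show by induction that $\pi_\eta f$ is trivial.

  Suppose that $\pi_\eta f$ maps a conull set into the orbit of $y$.
  Choose $\gamma(x)\in\Gamma$ in a Borel way so that $\gamma(x)\pi_\eta f(x) = y$.
  Then $x\mapsto\gamma(x)\pi_{\eta+1}f(x)$ is a homomorphism
  to the action of the stabilizer of $y$ on the fiber over $y$.
  This action is isometric,
  so $\pi_{\eta+1}f$ is trivial by Theorem~\ref{ThmTame}.
  At a limit stage $\eta$,
  the map $\pi_\eta f$ sends a conull set into a countable product of countable $\Gamma$-sets,
  so Theorem~\ref{ThmTame} applies again.
\end{proof}

For Lipschitz relations,
the point is that $O(n)$ digits of $f(x)$ would control exponentially many coordinates of $x$.

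\begin{proof}[Proof of Theorem~\ref{ThmLip}]
  Let $(g_i)_{i\in\N}$ be Lipschitz maps whose graphs cover $F$,
  and suppose that $f$ is a homomorphism from $E^X_\Lambda$ to $F$
  which is countable-to-one on a conull Borel set $X_0$.
  By Lusin--Novikov,
  there is a Borel map $e:X\to\N$ such that $(f,e)$ is injective on $X_0$.
  Let $i(s,x)$ be least such that $f(sx) = g_{i(s,x)}(f(x))$.
  Fix $M$ with $2^M\ge 2|S|^2$,
  and let $\chi(x)$ be the restriction of $x$ to $\{1_\Lambda\}\times M$.
  The variables $\chi(\lambda x)$, for $\lambda\in\Lambda$,
  are independent and uniform on a set of size $2^M$.
  Let
  \[
    h(x) := \bigl(\chi(x),\ (i(s,x))_{s\in S},\ (e(sx))_{s\in S}\bigr).
  \]

  By Lusin's theorem,
  there is a compact set $C\subset X_0$ with $\mu(C)\ge 39/40$
  on which $f$ is continuous and $e$ and $h$ are locally constant.
  Since $(f,e)$ is a continuous injection on $C$,
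  there is $\delta > 0$ such that $h(x) = h(y)$
  whenever $x,y\in C$ satisfy $e(x) = e(y)$ and $|f(x)-f(y)| < \delta$.
  Let $L\ge 1$ be a common Lipschitz constant
  for the finitely many maps $g_{i(s,x)}$ with $s\in S$ and $x\in C$.
  Call $x$ and $y$ \textbf{$n$-close} if $e(x) = e(y)$ and $|f(x)-f(y)| < \delta L^{-n}$.
  If $x,y\in C$ are $(n+1)$-close,
  then $h(x) = h(y)$,
  so $sx$ and $sy$ are $n$-close for every $s\in S$.

  Let $K\subset C$ be as in Proposition~\ref{Core},
  and let $a_n$ be the $\mu^2$-measure of the set of $n$-close pairs in $K^2$.
  Since $f(C)$ is bounded and $e(C)$ is finite,
  we can partition $K$ into $O(L^{dn})$ Borel sets of pairwise $n$-close points.
  By Cauchy--Schwarz,
  there is a constant $c > 0$ with
  \begin{equation}\label{Lower}
    a_n\ge cL^{-dn}
    \quad\text{for all $n$}.
  \end{equation}

  On the other hand, let $x,y\in K$ be $n$-close.
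  Define subsets of $\Lambda$ by $W_0 := \{1_\Lambda\}$ and
  \[
    W_{j+1} := \{sw : s\in S,\ w\in W_j,\ swx\in K,\ swy\in K\}.
  \]
  If $j\le n$ and $w\in W_j$,
  then $wx$ and $wy$ are $(n-j)$-close points of $K$,
  so $\chi(wx) = \chi(wy)$.
  By the choice of $K$, we have $P1_{W_{j+1}}\ge 4/5$ on $W_j$, and thus
  \[
    \tfrac45|W_j|
    \le \langle P1_{W_{j+1}},1_{W_j}\rangle_{\ell^2(\Lambda)}
    \le \tfrac1{40}\sqrt{|W_j|\,|W_{j+1}|}.
  \]
  In particular, $|W_{j+1}|\ge 2|W_j|$.
  The set $W_0\cup\cdots\cup W_n$ is connected in the graph with edges $\{w,sw\}$,
  so it has a connected subset $W\ni 1_\Lambda$ of size $k := 2^n$.
  There are at most $|S|^{2k}$ such sets,
  since each is traced out by a walk of length $2(k-1)$ from $1_\Lambda$.
  For a fixed $W$,
  the set of pairs with $\chi(wx) = \chi(wy)$ for all $w\in W$ has measure $2^{-Mk}$.
  Therefore
  \[
    a_n\le|S|^{2k}2^{-Mk}\le 2^{-2^n},
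  \]
  which contradicts \eqref{Lower} for large $n$.
\end{proof}

Lipschitz cannot be weakened to H\"older here.
Enumerate $F_2 = (\lambda_i)_{i\in\N}$ in order of word length,
and embed $2^{F_2}$ in $\R$ by $x\mapsto\sum_i x(\lambda_i)3^{-i}$.
Then the shift acts by H\"older maps,
and its orbit equivalence relation is $E_\infty$.

\begin{proof}[Proof of Corollary~\ref{CorList}]
  Take $\Lambda = F_2$.
  The free part of $X$ is conull and reduces to $E_{\infty T}$.
  So a reduction from $E_{\infty T}$ to $F$ gives a homomorphism from $E^X_\Lambda$ to $F$
  which is countable-to-one on a conull set, and hence nontrivial.
  In cases (1)--(4),
  this is excluded by Theorem~\ref{ThmTame}, Example~\ref{Examples} and Corollary~\ref{CorDistal}.
  In case (5),
  embed the manifold as a submanifold of some $\R^d$.
  Each diffeomorphism is Lipschitz on the members of a countable open cover,
  and each of these restrictions extends to a Lipschitz map $\R^d\to\R^d$.
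  So Theorem~\ref{ThmLip} applies.
\end{proof}

For the last theorem,
we use Ioana's cocycle superrigidity theorem \cite[Theorem B]{Ioa11} in the following form.
Let $\Gamma$ be an infinite residually finite group with property (T),
acting by translation on its profinite completion $G$ with Haar measure.
Then every Borel cocycle from $\Gamma\times G$ to a countable group is cohomologous, almost everywhere,
to one which factors through $\Gamma\times G/G_0$ for some open normal subgroup $G_0$ of $G$.

\begin{proof}[Proof of Theorem~\ref{ThmUnbdd}]
  Let $F$ be induced by a free action of $\Delta$.
  The group $\Delta$ has countably many finitely generated subgroups,
  and up to isomorphism,
  each of them is a finite index normal subgroup of only countably many groups.
  By \cite{Gri84},
  there are uncountably many non-isomorphic infinite finitely generated residually finite $2$-groups.
  So one of them, say $H$, has no finite index subgroup which embeds in $\Delta$.

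  Let $\Gamma := \EL_3(\mb F_2[H])$, the group generated by the elementary matrices.
  It is residually finite since $H$ is,
  and it has property (T),
  as does $\EL_3$ of every finitely generated unital ring \cite{EJ10}.
  By Whitehead's lemma,
  $\Gamma$ contains $\diag(h,1,1)$ for every $h\in[H,H]$.
  Since $[H,H]$ has finite index in $H$,
  no finite index subgroup of $\Gamma$ embeds in $\Delta$.

  Let $G$ be the profinite completion of $\Gamma$,
  and suppose that $f$ reduces $G/\Gamma$ to $F$.
  By freeness, $f$ determines a cocycle $\Gamma\times G\to\Delta$.
  By Ioana's theorem,
  after moving the values of $f$ within their $F$-classes,
  there are an open normal subgroup $G_0$ and a homomorphism $\pi:\Gamma\cap G_0\to\Delta$
  such that $f(\gamma g) = \pi(\gamma)f(g)$ for all $\gamma\in\Gamma\cap G_0$ and almost all $g\in G_0$.
  Since $f$ is countable-to-one,
  the action of $\ker\pi$ is smooth on a conull subset of $G_0$.
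  This action is free and preserves a finite measure,
  so $\ker\pi$ is finite.
  By residual finiteness,
  $\pi$ is injective on a finite index subgroup of $\Gamma$,
  which is a contradiction.
\end{proof}

Frisch and Shinko also asked whether the set $Z_\omega(G)$ of elements with countable conjugacy class
can be $\mathbf\Pi^1_1$-complete for a Polish group $G$.
It cannot.
By the Baire category theorem,
$g\in Z_\omega(G)$ if and only if the centralizer of $g$ is open.
So $Z_\omega(G)$ is the union of the centralizers of the members of a countable neighbourhood basis at the identity,
and is therefore $F_\sigma$.

Two problems are left open by our arguments.

\begin{qn}
  In the setting of Theorem~\ref{ThmLip},
  is every Borel homomorphism from $[0,1]^\Lambda$ to $F$ trivial?
\end{qn}

\begin{qn}
  Is every tame Borel action of a countable amenable group hyperfinite?
  In particular,
  is $G/\Gamma$ hyperfinite whenever $\Gamma$ is amenable?
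\end{qn}

\end{document}
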